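\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\vs}{\langle v_*\rangle}
\newcommand{\tf}{\tilde f}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}

\numberwithin{equation}{section}

\title[Convergence to equilibrium for the Landau--Fermi--Dirac equation]{Uniform smoothness and convergence to equilibrium for the inhomogeneous Landau--Fermi--Dirac equation}
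\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study large solutions of the Landau--Fermi--Dirac equation with Coulomb potential on the three-dimensional torus. Golding and Henderson recently constructed global smooth solutions, with bounds that grow exponentially in time, and left open whether these solutions blow up in infinite time or relax to equilibrium. We prove that every such solution is bounded in the Schwartz class uniformly in time, and converges faster than any power of $t$ to the Fermi--Dirac distribution with the same mass, momentum, and energy. No smallness, symmetry, or \emph{a priori} bound is assumed. The proof combines new time-independent moment bounds with the iteration of local Schauder estimates.
\end{abstract}

\maketitle

\section{Introduction}

The Landau--Fermi--Dirac equation describes a gas of charged fermions through its occupation number $f(t,x,v)\in[0,1]$. For Coulomb interactions, it reads
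\begin{equation}\label{e:main}
\partial_t f+v\cdot\nabla_x f=\nabla_v\cdot\int_{\R^3}a(v-v_*)\big[\tf_*\nabla f-\tf\,\nabla f_*\big]\dd v_*,\qquad
a(z)=\frac1{8\pi|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big).
\end{equation}
Here $t>0$, $x\in\T^3$, $v\in\R^3$, $\tf=f(1-f)$, and a star denotes evaluation at $v_*$. Let $b(z)=\nabla\cdot a(z)=-z/(4\pi|z|^3)$, and put $A[h]=a*h$ and $B[h]=b*h$, with convolutions in $v$. Then $\nabla\cdot A[h]=B[h]$ and $\nabla\cdot B[h]=-h$. Writing $\cT=\partial_t+v\cdot\nabla_x$, $A=A[\tf]$, and $B=B[f]$, we obtain the divergence form
\begin{equation}\label{e:div}
\cT f=\nabla_v\cdot J,\qquad J=A\nabla_vf-B\tf,
\end{equation}
and the nondivergence form
\begin{equation}\label{e:nondiv}
\cT f=A:D_v^2f+\bar B\cdot\nabla_vf+\tf f,\qquad \bar B=B[\tf]-(1-2f)B.
\end{equation}

We work with the following class of solutions.

\begin{definition}\label{d:solution}
A global smooth solution is a function $f\in C^\infty((0,\infty)\times\T^3\times\R^3)$ that solves \eqref{e:main}, satisfies $0<f<1$, and decays with all its derivatives faster than any power of $|v|$, locally uniformly in $t>0$.
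\end{definition}

Golding and Henderson \cite[Theorems 1.1, 1.3, and 1.4]{GH} constructed such a solution for every datum $0\le f_{\rm in}\le1$ that decays faster than any power of $|v|$ and satisfies $\delta\le f_{\rm in}\le1-\delta$ on some ball of phase space, for some $\delta>0$. This covers every nonzero Schwartz function with values in $[0,1]$.

Global smooth solutions conserve the total mass, momentum, and energy. With $\psi(y)=\log\frac y{1-y}$ and $|\xi|_a^2=\xi\cdot a(v-v_*)\xi$, they also satisfy the $H$-theorem
\begin{equation}\label{e:H}
\frac{\dd}{\dd t}\mathcal H(f)=-D(t),\qquad D=\frac12\iiint\tf\tf_*\,\big|\nabla\psi(f)-\nabla\psi(f)_*\big|_a^2\dd v_*\dd v\dd x,
\end{equation}
where $\mathcal H(f)=\iint\big(f\log f+(1-f)\log(1-f)\big)\dd v\dd x$. The smooth equilibria are the Fermi--Dirac distributions
\begin{equation}\label{e:FD}
F(v)=\big(1+e^{\beta|v-u|^2-\alpha}\big)^{-1},\qquad \alpha\in\R,\quad\beta>0,\quad u\in\R^3.
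\end{equation}

The bounds of \cite{GH} on the mass and energy densities grow like $e^{Kt}$. As pointed out there, such bounds do not exclude blow-up in infinite time, and they do not permit the use of the standard theory of convergence to equilibrium. Our main result settles both questions.

\begin{theorem}\label{t:main}
Let $f$ be a global smooth solution of \eqref{e:main}. For every $k\geq0$ and every partial derivative $\partial$ in $(t,x,v)$, of any order,
\begin{equation}\label{e:uniform}
\sup_{t\ge1,\ x\in\T^3,\ v\in\R^3}(1+|v|)^k\,|\partial f(t,x,v)|<\infty.
\end{equation}
There is a unique Fermi--Dirac distribution $F$ with the same total mass, momentum, and energy as $f$, and for every $n\geq0$,
\begin{equation}\label{e:rate}
|\partial(f-F)(t,x,v)|\le C\,t^{-n}(1+|v|)^{-k},\qquad t\ge1.
\end{equation}
The constant $C$ depends on $f$, $\partial$, $k$, and $n$.
\end{theorem}

In particular, the mass and energy densities stay bounded for all time, and no energy escapes to infinite velocity. One step of the proof (Lemma \ref{l:limit}) uses compactness, so the constants are not explicit.

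We follow the scheme of Henderson and Snelson \cite{HS}. Once $f$ decays rapidly in $v$ and $A$ is elliptic, local regularity estimates can be passed back and forth between $f$ and its nonlocal coefficients, because each pass costs only a power of $|v|$. All of these estimates are local in time. They therefore give \eqref{e:uniform} if decay and ellipticity hold with time-independent constants. The obstacle is that each of these two properties seems to require the other. Fast particles are slowed only where slow particles are present, and concentrations of fast particles may expel the slow ones. We break this circle with three estimates:
\begin{enumerate}
\item[1.] The set of $(t,x)$ where ellipticity fails has measure at most $\sigma^{4-\eps}$, where $\sigma$ is the $L^2_{t,x}$ norm of the diffusion produced by the fast particles (Proposition \ref{p:bad}).
\item[2.] Outside this set, a weighted entropy of the fast particles is dissipated, up to errors due to collisions between two fast particles (Proposition \ref{p:entropy}).
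\item[3.] These collisions are controlled by a small multiple of the dissipation, plus the mass of the fast particles that lie in the degenerate set (Proposition \ref{p:average}).
\end{enumerate}
The resulting system of inequalities is superlinear in $\sigma^2$, which allows us to close it.

\subsection{Related work}

Desvillettes and Villani \cite{DV} proved convergence at the rate $O(t^{-\infty})$ for solutions of the Boltzmann equation that are assumed to be smooth, rapidly decaying, and positive, uniformly in time. For the classical Landau equation, uniform smoothness follows from assumed bounds on the hydrodynamic quantities, supplemented for very soft potentials by bounds on $\|f\|_{L^\infty}$ and on a higher moment \cite{GIMV,CSS,HS}. Unconditional results are available near equilibrium \cite{Guo}. Golding, Henderson, and Silvestre \cite{GHS} showed that bounded solutions of the Landau--Coulomb equation keep their decay on finite time intervals. For very hard potentials, the hydrodynamic fields can blow up while $f$ stays bounded \cite{BCGJVY}.

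For the spatially homogeneous Landau--Fermi--Dirac equation, regularity and long-time behavior were studied by Golding--Gualdani--Zamponi \cite{GGZ} in the Coulomb case and by Alonso--Bagland--Desvillettes--Lods \cite{ABDL} for moderately soft potentials. In the inhomogeneous case, Sampaio \cite{Sampaio} constructed global weak solutions. The closest work to ours is \cite{GH}, which we use for the existence of solutions. We know of no earlier result on time-independent regularity or convergence to equilibrium for large inhomogeneous solutions of \eqref{e:main}.

Several auxiliary arguments are adapted from earlier work. The identification of limit points in Lemma \ref{l:limit} follows the method of Desvillettes \cite{Desv} and Lions \cite{Lions}, with the factor $\tf$ treated as in \cite{Sampaio}. We run De Giorgi's iteration with barriers in place of cutoffs, as in \cite{CV}. Trading moments for decay in time is standard for soft potentials \cite{TV}.

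\subsection{Averaging estimates}

Until the last section, we have neither a pointwise upper bound nor a pointwise lower bound on $A$ that is uniform in time. We rely on two linear estimates that require no such bounds. The first is a consequence of Serre's compensated integrability \cite{Serre1,Serre2}, and it sees the collision flux only through its $L^1$ norm. The second is a hypoelliptic averaging estimate in the spirit of \cite{Bouchut}, proved with a multiplier as in \cite{AL,JLT}. It requires angular regularity in $v$ only outside an arbitrary exceptional set, and it measures the flux in $H^{-1}_x$. This norm is useful because $L^{6/5}(\T^3)\subset H^{-1}(\T^3)$, so the diffusion matrix enters only through its $L^{3/2}_x$ norm. At speed $V$, conservation of energy bounds that norm by $C/V$, which is its size at equilibrium.

\subsection{Organization of the paper}

Section \ref{s:linear} contains the two linear estimates. Section \ref{s:bounded} treats bounded velocities, and Section \ref{s:moments} bounds the moments uniformly in time. In Section \ref{s:smooth}, we deduce pointwise decay, smoothness, and convergence. Elementary bounds on the coefficients are collected in Appendix \ref{s:A}.

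\subsection{Notation}

We take $\T^3=(\R/2\pi\mathbb Z)^3$; the period plays no role. We write $\vv=(1+|v|^2)^{1/2}$, $z=v-v_*$, $\nabla=\nabla_v$, and $\Phi[h]=|\cdot|^{-1}*h$. The ball of radius $R$ centered at the origin is $B_R$. In a bound of the form $X\lesssim Y$, the constant may depend on the solution and on fixed parameters, but never on time or on the speeds $V$ and $V'$. We write $X\approx Y$ for a two-sided bound. The exponent $\eps>0$ is arbitrarily small and may change from line to line.

Since $f\le1$ and the energy is conserved, $\int f\dd v$ is bounded in $L^\infty_tL^{5/3}_x$. The integrand of $\mathcal H$ is $O(\tf^{3/4})$, so by H\"older's inequality its integral over $\{|v|\geq R\}$ is $O(R^{-3/4})$. In particular $\mathcal H(f)$ is bounded, and $\int_1^\infty D\dd t<\infty$.

\section{Averaging estimates for linear kinetic equations}\label{s:linear}

In this section, $V\ge1$, $I=[t_1,t_2]$, and $G:I\times\T^3\times\R^3\to[0,1]$ is a Lipschitz solution of
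\begin{equation}\label{e:linear}
\cT G=\nabla\cdot H+S-\nu.
\end{equation}
The functions $H$ and $S$ are bounded, $\nu$ is a nonnegative measure, and $G,H,S,\nu$ are supported in $\{|v|\le4V\}$. We let $\mu(t)=\iint G\dd v\dd x$, and we take norms over all variables unless otherwise indicated. Integrating \eqref{e:linear} gives
\begin{equation}\label{e:nu}
\|\nu\|\le\mu(t_1)+\|S\|_{L^1}.
\end{equation}

\begin{lemma}\label{l:serre}
If $|I|\le2$, then
\[
\int_I\int_{\T^3}\Big(\int G\dd v\Big)^2\dd x\dd t\lesssim V^2\sup_I\mu^{4/3}+V\big(V^{-1}\|H\|_{L^1}+\|S\|_{L^1}\big)^{4/3}.
\]
\end{lemma}

\begin{proof}
We use the following theorem of Serre \cite{Serre1,Serre2}: if $M$ is an integrable, compactly supported field of positive semidefinite symmetric matrices on $\R^4$, whose row-wise divergence is a finite measure, then $\int(\det M)^{1/3}\le C\|\operatorname{Div}M\|^{4/3}$.

First let $V=1$, and set $M=\int G\,(1,v)\otimes(1,v)\dd v$. Then $\det M=m\det\Gamma$, where $m=\int G\dd v$, $\Gamma=\int G\,(v-\bar v)\otimes(v-\bar v)\dd v$, and $\bar v$ is the mean velocity. By Chebyshev's inequality, half of the mass lies in the ellipsoid $\{(v-\bar v)\cdot\Gamma^{-1}(v-\bar v)\le6/m\}$. Since $G\le1$, we get $m\lesssim m^{-3/2}(\det\Gamma)^{1/2}$, that is, $m^2\lesssim(\det M)^{1/3}$. Extend $M$ periodically in $x$, and multiply it by $\one_I(t)$ and by a cutoff in $x$. Serre's theorem and \eqref{e:linear} give
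\[
\iint m^2\dd x\dd t\lesssim\big(\sup\mu+\|H\|_{L^1}+\|S\|_{L^1}+\|\nu\|\big)^{4/3}.
\]
For general $V$, apply this to $G(t/V,x,Vv)$. On each subinterval of length at most $1/V$, we obtain the bound $V(\sup\mu+V^{-1}\|H\|_{L^1}+\|S\|_{L^1}+\|\nu\|)^{4/3}$, with norms taken over the subinterval. Now sum over $O(V)$ subintervals and use \eqref{e:nu}.
\end{proof}

\begin{proposition}\label{p:average}
Assume that $\mu\lesssim V^{-2}$ on $I$. For every measurable $\cB\subset I\times\T^3$,
\begin{align*}
V^{-2}\int\frac{GG_*}{|z|}\dd v_*\dd v\dd x\dd t\lesssim{}&V^{-1}\big(\mu(t_1)+\|S\|_{L^1}\big)+V^{3/4}\|H\|^2_{L^2_tH^{-1}_xL^2_v}\\
&+V^{-13/4+\eps}\big(\|G\|_{L^1}+\|\one_{\cB^c}\,v\times\nabla G\|_{L^2}^2\big)+V^{-3/2}\|\one_\cB G\|_{L^1}.
\end{align*}
The constant does not depend on $I$ or $\cB$.
\end{proposition}

\begin{proof}
Let $\hat G(t,k,\eta)$ be the Fourier transform in $(x,v)$. Let $y(\eta)=(|\eta|^2+V^{-2})^{-1}$, which is the Fourier transform of $e^{-|z|/V}/(4\pi|z|)$. The left-hand side is bounded by $CV^{-2}\int_I\sum_k\int y|\hat G|^2\dd\eta\dd t$. By Lemma \ref{l:potential}, applied to the $x$-average of $G$, the mode $k=0$ contributes at most $CV^{-2}\int_I\mu^{5/3}\lesssim V^{-10/3}\|G\|_{L^1}$.

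Let $K=V^{5/8}$, and let $\zeta(\eta)$ be a radial cutoff at scale $K$, equal to $1$ on $B_K$ and supported in $B_{2K}$. For $k\ne0$, define
\[
p(k,\eta)=\zeta(\eta)\int_0^\infty y(\eta-sk)\dd s,\qquad \omega(k,\eta)=1+\frac{|\eta|\one_{|\eta|\le2K}}{(|\eta_\perp|^2+V^{-2})^{1/2}},
\]
where $\eta_\perp$ is the component of $\eta$ orthogonal to $k$. The integral in $s$ is at most $\pi|k|^{-1}(|\eta_\perp|^2+V^{-2})^{-1/2}$, and applying $k\cdot\nabla_\eta$ to it gives $y$. Hence
\begin{equation}\label{e:symbol}
|k\cdot\nabla_\eta p-y|\lesssim K^{-2}\omega,\qquad|\eta|p\lesssim\omega/|k|,\qquad0\le p\lesssim V,\qquad\omega\lesssim KV.
\end{equation}

Let $P=\int_0^\infty P_s\dd s$, where $P_s$ has symbol $\zeta(\eta)y(\eta-sk)\one_{k\neq0}$. We claim that $\|PG\|_{L^\infty}\lesssim V$. Since $y(\eta-sk)$ is the Fourier transform of a measure of mass $V^2$, we have $\|P_sG\|_{L^\infty}\lesssim V^2$. We also have $\int_{B_{2K}}y(\eta-sk)^2\dd\eta\lesssim V(1+s|k|/K)^{-4}$, and the sum of this over $k\ne0$ is $O(V(K/s)^3)$. As $\|G(t)\|_{L^2}\le\mu^{1/2}\lesssim V^{-1}$, the Cauchy--Schwarz inequality gives
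\[
\|PG\|_{L^\infty}\lesssim\int_0^\infty\min\big\{V^2,V^{-1/2}(K/s)^{3/2}\big\}\dd s\lesssim KV^{1/3}\le V.
\]

In Fourier variables, $\cT=\partial_t-k\cdot\nabla_\eta$. We test \eqref{e:linear} with $PG$. (To justify this, convolve $PG$ with a Fej\'er kernel in $x$, which preserves all of the bounds above, and pass to the limit.) Using \eqref{e:nu}, \eqref{e:symbol}, and Young's inequality, we find
\begin{align*}
\int_I\sum_{k\ne0}\int y|\hat G|^2\lesssim{}&V\big(\mu(t_1)+\|S\|_{L^1}\big)+V^{11/4}\|H\|^2_{L^2_tH^{-1}_xL^2_v}\\
&+\int_I\sum_{k\ne0}\int\big(K^{-2}\omega+V^{-11/4}\omega^2\big)|\hat G|^2.
\end{align*}
In the last term, split $G=\one_\cB G+\one_{\cB^c}G$. The weight is $O(V^{1/2})$, so the first part contributes at most $CV^{1/2}\|\one_\cB G\|_{L^1}$. For the second part, we bound the weight by $CV^{-5/4}\omega^2$. For fixed $k$ and $|\eta|$, and $r>1$, the $L^r(\mathbb S^2)$ norm of $\omega^2$ in the angular variable is $O((KV)^{2-2/r})$. Take $r$ close to $1$, and use H\"older's inequality and the embedding of $H^1(\mathbb S^2)$ into $L^{2r/(r-1)}(\mathbb S^2)$. Because rotations commute with the Fourier transform, the second part contributes at most
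\[
CV^{-5/4+\eps}\big(\|G\|_{L^2}^2+\|\one_{\cB^c}\,v\times\nabla G\|_{L^2}^2\big).
\]
Dividing by $V^2$ completes the proof.
\end{proof}

\section{Estimates at bounded velocities}\label{s:bounded}

From now on, $f$ is a fixed global smooth solution. Let $\Lambda_0(t,x)=1+\int f\vv^{-1}\dd v$. This function is bounded in $L^\infty_tL^{5/3}_x$. We begin with a local energy estimate.

\begin{lemma}\label{l:energy}
Let $j,Z\ge2$, and let $\phi$ be $f$ or $1-f$. Let $\Theta(t,v)\ge0$ be smooth, with $\Theta\ge1$ if $t=j-1$ or $|v|\ge Z$, and with $\|\Theta\|_{C^2([j-1,j+1]\times B_Z)}\le Z$. Put $w=(\phi-\Theta)_+$ and $U=\iiint\Lambda_0\one_{w>0}$, where time integrals are over $[j-1,j+1]$. Then, for an absolute constant $C$,
\[
\iiint A\nabla w\cdot\nabla w\le Z^CU,\qquad\iint\Big(\int w^2\dd v\Big)^2\dd x\dd t\le Z^CU^{4/3}.
\]
\end{lemma}

\begin{proof}
We have $\cT\phi=\nabla\cdot(A\nabla\phi\mp B\phi(1-\phi))$. With $\Gamma=\frac12(1-2\Theta)w^2-\frac23w^3$, we have $w(1-2\phi)\nabla w=\nabla\Gamma+w^2\nabla\Theta$. Since $\nabla\cdot B=-f$, it follows that
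\[
\cT w^2=\nabla\cdot(2wA\nabla w\mp2B\Gamma)+S-2A\nabla w\cdot\nabla w,
\]
where $|S|+|B\Gamma|+w|A|\le Z^C\Lambda_0\one_{w>0}$ by Lemma \ref{l:potential}. Integrating, we bound $\sup_t\iint w^2$ and $\iiint A\nabla w\cdot\nabla w$ by $Z^CU$. The Cauchy--Schwarz inequality then gives the same bound for $\|wA\nabla w\|_{L^1}$. The second estimate follows from Lemma \ref{l:serre} with $G=w^2$.
\end{proof}

Next, we identify the limit points of $f$. At this stage, we cannot exclude that they have less energy than $f$.

\begin{lemma}\label{l:limit}
There is a family $\mathcal F$ of Fermi--Dirac distributions, whose parameters $(\alpha,\beta,u)$ range over a compact subset of $\R\times(0,\infty)\times\R^3$, with the following property. Every sequence $t_n\to\infty$ has a subsequence along which $f_n=f(t_n+\cdot)$ converges in $L^1_{\rm loc}(\R\times\T^3\times\R^3)$ to an element of $\mathcal F$.
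\end{lemma}

\begin{proof}
Lemma \ref{l:energy}, with $\Theta=0$ on a given compact set, shows that $A_n\nabla f_n\cdot\nabla f_n$ is bounded in $L^1_{\rm loc}$. We have $J=\int a\,\tf\tf_*(\nabla\psi(f)-\nabla\psi(f)_*)\dd v_*$ and $\int_1^\infty D<\infty$. By the Cauchy--Schwarz inequality, $J_n$ and $J_n\cdot\nabla f_n$ tend to $0$ in $L^1_{\rm loc}$. Now
\[
\cT f_n=\nabla\cdot J_n,\qquad\cT\tf_n=\nabla\cdot\big((1-2f_n)J_n\big)+2J_n\cdot\nabla f_n.
\]
Along a subsequence, $f_n$ and $\tf_n$ therefore converge weakly-$*$ to limits $h$ and $G$ with $\cT h=\cT G=0$. Since $\mathcal H(f_n)\le\mathcal H(f(1))<0$, we have $G\not\equiv0$.

If a sequence is bounded in $L^\infty$, and its image under $\cT$ is a sum of $v$-derivatives of terms bounded in $L^1_{\rm loc}$, then its velocity averages are compact in $L^1_{\rm loc}$ \cite[Theorem 1.1.8]{BGP}. We may thus assume that, for almost every $(t,x)$, the convergences $f_n\rightharpoonup h$ and $\tf_n\rightharpoonup G$ hold in the variable $v$ alone, and the entropy dissipation at $(t,x)$ tends to $0$.

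Let $\mathcal O$ be the set of $(t,x)$ where $G(t,x,\cdot)\not\equiv0$. For almost every $(t,x)\in\mathcal O$, the matrices $A_n$ are uniformly positive on each ball for large $n$. By Fatou's lemma, a subsequence of $f_n(t,x,\cdot)$, depending on $(t,x)$, is then bounded in $H^1_{\rm loc}$. Consequently, at such a point, $h\in H^1_{\rm loc}$, $G=\tilde h:=h(1-h)$, and
\begin{equation}\label{e:cross}
z\times\big(\tilde h_*\nabla h-\tilde h\nabla h_*\big)=0.
\end{equation}
Let $X=\nabla h/\tilde h$ on $\{\tilde h>0\}$, and choose three generic points $p_0,p_1,p_2$ in this set. By \eqref{e:cross}, $X(p_i)-X(p_j)$ is a multiple of $p_i-p_j$. Summing around the triangle shows that the three factors agree. After subtracting a field $\xi-2\beta v$ from $X$, we therefore have $X(p_i)=0$. Then $(v-p_i)\times X(v)=0$ for each $i$, which forces $X(v)=0$. Since $\nabla h=0$ almost everywhere on $\{\tilde h=0\}$, we conclude that $\nabla h=\tilde h\,(\xi-2\beta v)$ on $\R^3$. Solving this equation along lines gives $0<h<1$ and $\psi(h)=\alpha'+\xi\cdot v-\beta|v|^2$. Here $\beta>0$ because $h$ is integrable.

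It follows that $\{G>0\}=\mathcal O\times\R^3$. Hence $\cT\one_{\mathcal O}=0$, and $\mathcal O$ has full measure. Thus $G=\tilde h$ almost everywhere, which implies that $f_n\to h$ strongly.

For almost every pair of points $(t,x)$, $(t',x')$ in $\R\times\R^3$, the two polynomials $\psi(h)$ agree at $v=(x-x')/(t-t')$. Using five generic points $(t',x')$, we see that $\alpha'$, $\xi$, and $\beta$ are smooth. The equation $\cT\psi(h)=0$ now reads
\[
\nabla_x\beta=0,\qquad\nabla_x^{\rm sym}\xi=\partial_t\beta\,I,\qquad\partial_t\xi+\nabla_x\alpha'=0,\qquad\partial_t\alpha'=0.
\]
Averaging the second equation over $\T^3$ gives $\partial_t\beta=0$, and then $\xi=\xi(t)$. Averaging the third shows that $\xi$, and hence $\alpha'$, is constant.

Thus $h$ has the form \eqref{e:FD}. It has the mass of $f$, at most the energy of $f$, and $\mathcal H(h)\le\mathcal H(f(1))<0$. These conditions define a compact family. Indeed, the mass determines $\beta$ in terms of $\alpha$. At fixed mass, $\mathcal H\to0$ as $\alpha\to\infty$, and the energy diverges as $\alpha\to-\infty$ or $|u|\to\infty$.
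\end{proof}

Define
\[
\theta_L(v)=\big(1+e^{-L}\vv^4\big)^{-1},\qquad\underline\theta(v)=c_0\big(1-|v|^2/4\big).
\]
We fix $L_0$ large and $c_0>0$ small, so that $\underline\theta<F<\theta_{L_0}$ on $\R^3$ for every $F\in\mathcal F$. Let
\[
\varrho_R(t,x)=\big|\{v\in B_R:f\notin[\underline\theta,\theta_{L_0}]\}\big|,\qquad\cB=\{(t,x):\varrho_1>|B_1|/2\},
\]
and let $\cB_j$ be the part of $\cB$ with $t\in[j,j+1]$. By Lemma \ref{l:elliptic},
\begin{equation}\label{e:elliptic}
\xi\cdot A\big[\tf\one_{f\le\theta_{L_0}}\big]\xi\gtrsim\vv^{-3}\big(|v\times\xi|^2+|\xi|^2\big)\qquad\text{for }(t,x)\notin\cB.
\end{equation}
Given $L\ge L_0$, we write
\[
\theta=\theta_L,\qquad g=(f-\theta)_+,\qquad\chi=\one_{f>\theta},\qquad\sigma_j^2=\int_{j-1}^{j+1}\int_{\T^3}\Big(\int g\vv^{-1}\dd v\Big)^2\dd x\dd t.
\]
The function $g$ describes the fast particles of the introduction.

\begin{proposition}\label{p:bad}
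Let $R\ge2$, $L\geq L_0$, and $y_j=\int_j^{j+1}\int\varrho_R\dd x\dd t$. Then $y_j$ and $|\cB_j|$ tend to $0$, and for all large $j$,
\[
y_j\lesssim\sigma_j^{3-\eps},\qquad|\cB_j|\lesssim\sigma_j^{4-\eps}.
\]
If $\Lambda_0\in L^\infty([1,\infty);L^8(\T^3))$, then $y_j=0$ for all large $j$.
\end{proposition}

\begin{proof}
Choose $\omega\in(0,1)$ with $\underline\theta+2\omega\le F\le\theta_{L_0}-2\omega$ on $B_{2R}$ for all $F\in\mathcal F$. Let $\zeta(v)$ be a cutoff equal to $1$ on $B_R$ and supported in $B_{2R}$. Let $\tau_n(t)$ increase from $0$ to $1$ on $[j-2^{-n},j-2^{-n-1}]$. We apply Lemma \ref{l:energy} with
\[
\Theta_n=\Theta+2(1-\tau_n\zeta)-2^{-n}\omega,
\]
for both $(\phi,\Theta)=(f,\theta_{L_0})$ and $(\phi,\Theta)=(1-f,1-\underline\theta)$. Let $r_n(t,x)$ be the sum of the measures of the two sets $\{v:\phi>\Theta_n\}$, and let $U_n=\iint\Lambda_0r_n$. On $[j,j+1]$ we have $\varrho_R\le r_n$, so $y_j\leq U_n$ and $|\cB_j|\lesssim\iint r_{n+1}^2$ for all $n$. By Lemma \ref{l:limit}, $U_0\to0$ as $j\to\infty$. Since $|\cB_j|\lesssim y_j$, this proves the first claim.

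Because $\Theta_{n+1}-\Theta_n\ge2^{-n-1}\omega$, Lemma \ref{l:energy} gives
\[
\iint r_{n+1}^2\le C^{n+1}U_n^{4/3},\qquad\iint r_{n+1}^{1/3}\le C^{n+1}U_n.
\]
Outside $\cB$, the second bound follows from \eqref{e:elliptic} and the Sobolev inequality $\|w\|_{L^6_v}\lesssim\|\nabla w\|_{L^2_v}$. At a point of $\cB$ where $r_{n+1}>0$, we have $\tau_n=1$, so $r_n\ge|B_1|/2$ and $r_{n+1}^{1/3}\lesssim r_n$. Interpolating,
\begin{equation}\label{e:interp}
\|r_{n+1}\|_{L^1}\le C^{n+1}U_n^{17/15},\qquad\|r_{n+1}\|_{L^{8/7}}\le C^{n+1}U_n^{61/60}.
\end{equation}
If $\Lambda_0\in L^\infty_tL^8_x$, then $U_{n+1}\le C^{n+1}U_n^{61/60}$, and $U_n\to0$ when $j$ is large.

In general, $\Lambda_0\lesssim1+\int g\vv^{-1}\dd v$, so that
\[
U_{n+1}\le C^{n+1}\big(U_n^{17/15}+\sigma_jU_n^{2/3}\big).
\]
Fix $\delta\in(0,1/10)$ and set $u_n=u_0^{(1+\delta/2)^n}$, with $u_0$ so small that $2C^{n+1}u_n^{\delta/2}\le1$ for all $n$. For large $j$, we have $U_0\le u_0$. If $U_n\le u_n$ and $\sigma_j\le u_n^{1/3+\delta}$, then $U_{n+1}\le u_{n+1}$. This settles the case $\sigma_j=0$. Otherwise, let $n$ be the first index with $u_n^{1/3+\delta}<\sigma_j$. Then $y_j\le u_n$ and $|\cB_j|\lesssim u_n^{4/3-\delta/2}$, and it remains to take $\delta$ small.
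\end{proof}

\section{Moment bounds that are uniform in time}\label{s:moments}

We fix the exponents
\[
\kappa=1/100,\qquad\lambda=2/9,\qquad\text{so that}\quad 3\kappa<\lambda<1/4-\kappa.
\]
The speeds $V$ and $V'$ range over $\{1,2,4,\dots\}$. Let $\Sigma_V=\{V\le\vv<2V\}$ and $\Sigma_V^*=\{V/4\le\vv<8V\}$. Let $\zeta_V$ be a radial cutoff at scale $V$, equal to $1$ on $\Sigma_V$ and supported in $\{V/2\le\vv\le4V\}$. Put $\Lambda=\vv^{-1}+\Phi[g]$. By Lemma \ref{l:potential}, $|A|+|B|^2+\Phi[f]\lesssim\Lambda$.

The mass at speed $V$ is measured by $m_V(t,x)=\int_{\Sigma_V}g\dd v$ and by the following functions of $t$:
\[
\mu_V=\int_{\T^3}\int_{\Sigma_V^*}g,\qquad\mu_V^\cB=\int_{\T^3}\int_{\Sigma_V^*}\one_\cB\,g,\qquad\hat\mu_V^\cB=\int_{\T^3}\int_{\Sigma_V^*}\one_\cB\,\chi f.
\]
These three are $O(V^{-2})$ by conservation of energy. Collisions between fast particles are measured by
\[
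N_V=V^{-2}\int_{\T^3}\iint_{\Sigma_V\times\Sigma_V}\frac{\chi f\,\chi_*f_*}{|z|},\qquad I_{V,V'}=V^{-3}\int_{\T^3}m_Vm_{V'},
\]
and the dissipation by
\[
\cD_V=\int_{\T^3}\int_{\Sigma_V^*}\chi\left(\frac{|J|^2}{\tf\Lambda}+\one_{\cB^c}\frac{|v\times\nabla f|^2+|\nabla f|^2}{V^3}+\frac{f\Lambda}{V^2}\right).
\]
Directly from the definitions,
\begin{equation}\label{e:trivial}
\|m_V\|_{L^2_x}^2\le\Big\|\int_{\Sigma_V}\chi f\dd v\Big\|_{L^2_x}^2\lesssim V^3N_V,\qquad\int_{\T^3}\int_{\Sigma_V^*}\chi f\lesssim V^3\cD_V.
\end{equation}
On compact time intervals, $\chi$ has bounded support in $v$, and $\tf$ is bounded below on that support. So all of these quantities are finite, and all sums over $V$ are finite sums.

Let $\tilde\theta=\theta(1-\theta)$, $J_\theta=A\nabla\theta-B\tilde\theta$, and $\tilde g=\chi(\tf-\tilde\theta)$. Note that $|\tilde g|\le g$. Approximating the positive part by smooth convex functions, we obtain from \eqref{e:div} a nonnegative measure $\nu$ such that
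\begin{equation}\label{e:kato}
\cT g=\nabla\cdot(A\nabla g-B\tilde g)+\chi\nabla\cdot J_\theta-\nu,\qquad\text{where}\quad A\nabla g-B\tilde g=\chi(J-J_\theta).
\end{equation}

\subsection{A weighted entropy inequality}

\begin{proposition}\label{p:entropy}
Let $s\ge1$ and $L\ge L_0$. There are constants $c>0$ and $R\geq2$, and a locally Lipschitz function $E_s(t)\approx\iint\vv^sg\dd v\dd x$, such that for almost every $t\ge1$,
\begin{equation}\label{e:entropy}
E_s'+c\sum_VV^s\big(V^{-\kappa}\cD_V+V^{-3}\mu_V\big)\lesssim\sum_VV^s\Big(V^{2\kappa}N_V+V^{-3}\hat\mu_V^\cB+V^{-\frac\kappa{2s}}\sum_{V'\le V}I_{V,V'}\Big)+\int\varrho_R\dd x.
\end{equation}
\end{proposition}

\begin{proof}
An integral without a differential is taken over all of the variables $x,v,v_*$ that appear. Let $\phi=\vv^s$, $w=\vv^{(s-\kappa)/2}$, $\bar w=w/\vv$, and $\ell=\log(2+|v|)$. Let $f^\flat=\min\{f,\theta\}=f-g$. We define
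\[
E_s=\int(\phi g+w^2h),\qquad h=\chi\int_\theta^f\big(\psi(y)-\psi(\theta)\big)\dd y.
\]
Since $0\le h\lesssim\ell g$, we have $E_s\approx\int\phi g$.

\medskip\noindent\emph{Step 1: the entropy.} Let $X=\nabla f/\tf$, and set
\[
\cP=\int\tf\tf_*\,|\chi wX-\chi_*w_*X_*|_a^2,\qquad\cR=\int\ell^2\bar w^2\chi f\Lambda.
\]
We claim that
\begin{equation}\label{e:step1}
\frac{\dd}{\dd t}\int w^2h+\frac14\cP\lesssim\cR,\qquad\sum_VV^{s-\kappa}\cD_V\lesssim\cP+\cR.
\end{equation}
On $\{f>\theta\}$, we have $wJ=\tf(\mathbf j+\mathbf r)$, where
\[
\mathbf j=\int a\,\tf_*(\chi wX-\chi_*w_*X_*)\dd v_*,\qquad\mathbf r=\int a\,(\chi_*w_*-w)\nabla f_*\dd v_*.
\]
By the Cauchy--Schwarz inequality, $\int\tf|\mathbf j|^2/\Lambda\lesssim\cP$. Using $\chi\nabla f=\nabla g+\chi\nabla\theta$ and integrating by parts, we write $\mathbf r=\mathbf r_1+\mathbf r_2+\mathbf r_3$, with
\[
\mathbf r_1=\int\big((w_*-w)b-a\nabla w_*\big)g_*\dd v_*,\qquad\mathbf r_2=\int a\,\chi_*w_*\nabla\theta_*\dd v_*,\qquad\mathbf r_3=-wB[f^\flat].
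\]
Since $|w-w_*|\lesssim|z|(\bar w+\bar w_*)$, we have $|\mathbf r|\lesssim\int(\bar w+\bar w_*)\chi_*f_*|z|^{-1}\dd v_*+w\vv^{-2}$. The Cauchy--Schwarz inequality and the symmetry between $v$ and $v_*$ now give
\begin{equation}\label{e:r}
\int\chi f|\mathbf r|^2/\Lambda\lesssim\cR.
\end{equation}
Hence $\int\chi w^2|J|^2/(\tf\Lambda)\lesssim\cP+\cR$. The second term of $\cD_V$ is controlled by the part of $\cP$ where $\chi=1$ and $\chi_*=0$, thanks to \eqref{e:elliptic}. The third is controlled by $\cR$. This proves the second bound in \eqref{e:step1}.

For the first bound, let $u=\psi(f)-\psi(\theta)$ and $Y=2u\nabla w-w\nabla\psi(\theta)$. Then $\nabla(w^2u_+)=\chi w(wX+Y)$, and so
\[
\frac{\dd}{\dd t}\int w^2h=-\int\chi\tf\,(wX+Y)\cdot(\mathbf j+\mathbf r)=-\frac12\cP-\int\chi\tf\,Y\cdot(\mathbf j+\mathbf r)-\int\chi w\nabla f\cdot\mathbf r.
\]
Since $\chi\tf|Y|^2\lesssim\ell^2\bar w^2\chi f$, the middle term is at most $C\cR^{1/2}(\cP+\cR)^{1/2}$. The last term equals
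\[
\int(g\nabla w-\chi w\nabla\theta)\cdot\mathbf r+\int gw\,\nabla\cdot\mathbf r.
\]
The first integral is $O(\cR)$ by \eqref{e:r}. Because $b$ is odd,
\[
\int gw\,\nabla\cdot\mathbf r_1=-\int gg_*w\,b\cdot(\nabla w+\nabla w_*)=-\frac12\int gg_*(w-w_*)\,b\cdot(\nabla w+\nabla w_*)=O(\cR).
\]
Finally, splitting the integral in $\mathbf r_2$ at $|z|=\vv/2$, we find
\[
|\nabla\cdot\mathbf r_2|+|\nabla\cdot\mathbf r_3|\lesssim w\vv^{-3}+\vv^{-1}\int\bar w_*\chi_*f_*|z|^{-1}\dd v_*.
\]
These terms also contribute $O(\cR)$, and \eqref{e:step1} follows.

\medskip\noindent\emph{Step 2: the moment.} We have $\nabla\phi=s\phi v/\vv^2$ and $\nabla\theta=-4\tilde\theta v/\vv^2$. Testing \eqref{e:kato} with $\phi$ gives
\begin{equation}\label{e:moment}
\frac{\dd}{\dd t}\int\phi g\le\int\tf_*\big(g\,\nabla\cdot(a\nabla\phi)+\chi\phi\,\nabla\cdot(a\nabla\theta)\big)+\int f_*\frac{\phi\;b\cdot v}{\vv^2}\big(s\tilde g+4\chi\tilde\theta(1-2\theta)\big)+\int\phi\chi f\tilde\theta.
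\end{equation}
Let $\eta\in(0,1/4)$, to be chosen. We call a pair $(v,v_*)$ \emph{slow} if $\vs\le\eta\vv$, \emph{fast} if $\vv\le\eta\vs$, and \emph{comparable} otherwise.

For slow pairs, we use Lemma \ref{l:radial} and the inequality
\[
s\tilde g+4\chi\tilde\theta(1-2\theta)\ge\chi\tf-C\theta\chi f.
\]
This inequality is clear if $\tf\ge\tilde\theta$. If $\tf<\tilde\theta$ and $f>\theta$, it holds because $f\ge1/2$. Define the friction term
\[
\mathcal K=\int_{\rm slow}\phi\vv^{-3}\chi\tf f_*.
\]
Since $f_*\le\min\{1,\theta_*+g_*\}$, slow pairs contribute at most
\[
-c\mathcal K+C\int_{\rm slow}\phi\vv^{-4}\vs\chi fg_*+C\int\ell\phi\vv^{-4}\chi f,
\]
with $c$ and $C$ independent of $\eta$.

We claim that the rest of \eqref{e:moment} is at most
\begin{equation}\label{e:rest}
C_\eta\int\phi\vv^{-4}\chi f+C_\eta\int_{\rm not\ slow}\phi\vv^{-2}\frac{\chi fg_*}{|z|}.
\end{equation}
Write $\nabla\cdot(a\nabla\phi)=a:D^2\phi+b\cdot\nabla\phi$, and similarly for $\theta$. Using $f_*\leq\theta_*+g_*$, the claim is immediate for the last integral in \eqref{e:moment}, for the terms containing $a$, and for fast pairs. It remains to treat the terms containing $b$, for comparable pairs. There we write $f_*=g_*+O(\theta_*)$ and $\tf_*=\tilde g_*+O(\theta_*)$. The terms with a factor $\theta$ or $\theta_*$ are bounded by $C\phi\vv^{-1}|z|^{-2}(\chi f\theta_*+\theta g_*)$, and they integrate to the first term of \eqref{e:rest}. What is left is
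\[
\int_{\rm comparable}(g\tilde g_*+\tilde gg_*)\,b\cdot\nabla\phi=\frac12\int_{\rm comparable}(g\tilde g_*+\tilde gg_*)\,b\cdot(\nabla\phi-\nabla\phi_*),
\]
which is bounded by the second term of \eqref{e:rest}.

\medskip\noindent\emph{Step 3: absorption.} Let $\mathcal E$ denote the right-hand side of \eqref{e:entropy}, and let $\mathcal M=\int\phi\vv^{-3}\chi f$. Friction does not act where $f=1$, so $\mathcal K$ alone does not control $\mathcal M$. We show that, for $R$ large depending on $\eta$,
\begin{equation}\label{e:M}
\mathcal M\le C\mathcal K+C\sum_VV^{s-\kappa}\cD_V+C_\eta\mathcal E.
\end{equation}
Bounded velocities and the set $\cB$ are covered by $\mathcal E$. Outside $\cB$, we have $\int_{B_1}f_*\dd v_*\gtrsim1$, so $\mathcal K$ controls the region where $f\le3/4$ and $\eta\vv\geq2$. Let $n(t,x)=|\Sigma_V\cap\{f>3/4\}|$, with $V$ large. The Sobolev inequality for $\zeta_V(f-1/2)_+$ gives $\int\one_{\cB^c}n^{1/3}\dd x\lesssim V^3\cD_V$. Since $n\le V^{-\kappa}n^{1/3}+V^{3\kappa/2}n^2$, the bound \eqref{e:M} follows from \eqref{e:trivial}.

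Next, for $V'\gtrsim\eta V$ we have
\[
V^{s-2}\int_{\T^3}\iint_{\Sigma_V\times\Sigma_{V'}}\frac{\chi f\,\chi_*f_*}{|z|}\le C_\eta V^{s-1/2}(V')^{1/2}(N_VN_{V'})^{1/2}\le C_\eta\big(V^sN_V\cdot(V')^sN_{V'}\big)^{1/2}.
\]
The first inequality follows from \eqref{e:trivial} if $V'\ge4V$, and from the positive definiteness of $|z|^{-1}$ otherwise. The second uses $s\ge1$. Hence the second term of \eqref{e:rest} is at most $C_\eta\mathcal E$, and so is the part of $\cR$ that comes from $g_*$ and from pairs that are not slow. Combining all of this with Steps 1 and 2, we obtain
\begin{align*}
E_s'+c\Big(\mathcal K+\mathcal M+\sum_VV^{s-\kappa}\cD_V\Big)\le{}&C\int_{\rm slow}\phi\vv^{-3}\Big(\ell^2\vv^{-\kappa}+\frac\vs\vv\Big)\chi fg_*\\
&+C_\eta\int\ell^2\phi\vv^{-3-\kappa}\chi f+C_\eta\mathcal E.
\end{align*}
In both integrals, the region $|v|\le R$ contributes at most $C_R\int\varrho_R$. For $|v|\ge R$, we have $\chi f\le2\chi\tf+2g$. We choose $\eta$ small and then $R$ large. Then $\mathcal M$ absorbs the second integral, and $\mathcal K$ absorbs the part of the first that contains $\chi\tf$. The part that contains $g$ is at most
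\[
C\sum_V\sum_{V'\le V}V^s\big(V^{-\kappa/2}+V'/V\big)I_{V,V'}.
\]
The terms with $V'\le V^{1-\kappa/(2s)}$ are bounded by $\mathcal E$. For the others, $V^s\le(V')^{s+\kappa}$ and $I_{V,V'}\lesssim N_V+N_{V'}$, so their sum is at most $C\sum_VV^{s+2\kappa}N_V$.
\end{proof}

\subsection{Collisions between fast particles}

We now apply the estimates of Section \ref{s:linear}.

\begin{lemma}\label{l:fast}
For $1\le t_1<t_2$ and $j\geq1$,
\begin{align}
\int_{t_1}^{t_2}N_V\dd t&\lesssim V^{-1}\mu_V(t_1)+\int_{t_1}^{t_2}\big(V^{-1/4+\eps}\cD_V+V^{-3/2}\mu_V^\cB\big)\dd t,\label{e:N}\\
\int_j^{j+1}\|m_V\|_{L^2_x}^2\dd t&\lesssim V^2\sup_{[j,j+1]}\mu_V^{4/3}+V\Big(\int_j^{j+1}\cD_V\dd t\Big)^{4/3}.\label{e:m}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{e:kato}, $G=\zeta_Vg$ solves \eqref{e:linear} with
\[
H=\zeta_V\chi(J-J_\theta),\qquad S=\zeta_V\chi\nabla\cdot J_\theta-\chi\nabla\zeta_V\cdot(J-J_\theta).
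\]
We claim that
\begin{equation}\label{e:sources}
\iint\big(|H|^2/\Lambda+|H|/V+|S|\big)\dd v\dd x\lesssim\cD_V.
\end{equation}
For the terms containing $J$, this follows from $|J|/V\le|J|^2/(\tf\Lambda)+f\Lambda/V^2$. On the support of $\zeta_V$, we have $\chi|J_\theta|^2/\Lambda\lesssim\chi\theta^2(\Lambda/V^2+1)\lesssim\chi f\Lambda/V^2$, and
\[
\chi\big(|\nabla\cdot J_\theta|+|J_\theta|/V\big)\lesssim\chi f\Lambda/V^2+V^{-5}\int_{|z|<V/4}g_*|z|^{-2}\dd v_*.
\]
The last term integrates to $O(V^{-4}\mu_V)$. This proves \eqref{e:sources}, and \eqref{e:m} follows from Lemma \ref{l:serre}.

Let $\Lambda_V(t,x)$ be the supremum of $\Lambda$ over the support of $\zeta_V$. By Lemma \ref{l:potential},
\[
\Lambda_V\lesssim V^{-1}\Big(1+\int f\dd v\Big)+\Big(\int_{\vv\ge V/4}f\dd v\Big)^{2/3}.
\]
Conservation of energy therefore gives $\|\Lambda_V\|_{L^{3/2}_x}\lesssim V^{-1}$. By the Sobolev and H\"older inequalities and \eqref{e:sources},
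\[
\|H\|_{H^{-1}_xL^2_v}^2\lesssim\|H\|_{L^{6/5}_xL^2_v}^2\lesssim\|\Lambda_V\|_{L^{3/2}_x}\cD_V\lesssim V^{-1}\cD_V.
\]
Moreover, $v\times\nabla G=\zeta_V\chi\,v\times\nabla f$, because $\theta$ and $\zeta_V$ are radial. Proposition \ref{p:average} and \eqref{e:trivial} now give \eqref{e:N} with $g$ in place of $\chi f$ in the definition of $N_V$. Finally, $\chi f=g+\chi\theta$ and $\Phi[\theta\one_{\Sigma_V}]\lesssim V^{-2}$, so the remaining part of $N_V$ is $O(V^{-1}\cD_V)$.
\end{proof}

\subsection{Closing the estimates}

We first show that a bound on one moment implies decay of the first moment, and of the degenerate set.

\begin{proposition}\label{p:decay}
Let $L\ge L_0$ and $s\ge2$, and assume that $\mu_V(t)\lesssim V^{-s}$ for $t\ge1$. If $0<q<(s-1)/3$, then for all $T\ge1$,
\begin{equation}\label{e:decay}
\sup_{t\ge T}\mu_V+\int_T^\infty\big(V^{-\kappa}\cD_V+V^\lambda N_V\big)\dd t\lesssim V^{-1}T^{-q}.
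\end{equation}
Moreover, $\int_1^\infty\int\varrho_R\dd x\dd t<\infty$ for every $R$, and $\sum_j|\cB_j|^{\vartheta/2}<\infty$ for every $\vartheta>3/(s+2)$.
\end{proposition}

\begin{proof}
Set
\[
\cN=\sum_VV^{1+\lambda}N_V,\qquad\cD=\sum_V\big(V^{1-\kappa}\cD_V+V^{-2}\mu_V\big),\qquad n_j=\int_{j-1}^{j+1}\cN\dd t.
\]
By \eqref{e:trivial}, we have $\sigma_j^2\lesssim n_j$ and $\sum_{V'\le V}VI_{V,V'}\lesssim\cN$, where the sum is over both speeds. Proposition \ref{p:entropy}, with exponent $1$, gives
\[
E_1'+c\cD\lesssim\cN+\sum_VV^{-2}\hat\mu^\cB_V+\int\varrho_R\dd x.
\]
We estimate $\cN$ by \eqref{e:N} for $V\geq V_0$, and by $N_V\le C_{V_0}\int\varrho_{2V_0}\dd x$ for $V<V_0$. Since $\lambda+\kappa<1/4$, the terms containing $\cD_V$ can be absorbed when $V_0$ is large. After increasing $R$, we obtain, for $1\le t_1\le T$,
\[
E_1(T)+\int_{t_1}^T(\cD+\cN)\lesssim E_1(t_1)+\int_{t_1}^Tr,\qquad r=\sum_VV^{\lambda-1/2}\hat\mu_V^\cB+\int\varrho_R\dd x.
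\]
Integrate this against $qt_1^{q-1}\dd t_1$, and add the case $t_1=1$. The result is
\begin{equation}\label{e:weighted}
T^qE_1(T)+\int_1^Tt^q(\cD+\cN)\dd t\lesssim1+\int_1^T\big(t^{q-1}E_1+t^qr\big)\dd t.
\end{equation}

Splitting the speeds at $V^3=\delta t$, we have $t^{q-1}E_1\le C\delta\,t^q\cD+C_\delta t^{q-1-(s-1)/3}$. For small $\delta$, the first term is absorbed. The second is integrable.

We turn to $r$. By \eqref{e:trivial} and the Cauchy--Schwarz inequality,
\[
\int_j^{j+1}\hat\mu_V^\cB\dd t\lesssim\min\big\{V^{-2},\,V(|\cB_j|n_j)^{1/2}\big\}\le V^{1/4}(|\cB_j|n_j)^{3/8}.
\]
For large $j$, Proposition \ref{p:bad} gives $|\cB_j|\lesssim n_j^{15/8}$ and $y_j\lesssim n_j^{4/3}$. Since $\lambda<1/4$, we conclude that
\[
\int_j^{j+1}r\dd t\lesssim(|\cB_j|n_j)^{3/8}+y_j\lesssim\big(|\cB_j|^{1/24}+y_j^{1/4}\big)n_j.
\]
The factor in front of $n_j$ tends to $0$. For integer $T$, the term containing $r$ in \eqref{e:weighted} is therefore absorbed, up to an additive constant. It follows that $t^q(\cD+\cN+r)$ is integrable, and then that $T^qE_1(T)$ is bounded for all $T$. This proves \eqref{e:decay}.

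We have also shown that $\sum_jj^qn_j<\infty$. By H\"older's inequality, $\sum_jn_j^\vartheta<\infty$ whenever $\vartheta>1/(1+q)$. The remaining claims follow from Proposition \ref{p:bad}.
\end{proof}

\begin{theorem}\label{t:moments}
For every $s\ge1$, there is $L\ge L_0$ such that
\begin{equation}\label{e:Ps}
\sup_{t\ge1}\mu_V+V^{-\kappa}\int_1^\infty\cD_V\dd t\lesssim V^{-s}.
\end{equation}
\end{theorem}

\begin{proof}
The case $s=1$ follows from Proposition \ref{p:decay} and conservation of energy. Assume that \eqref{e:Ps} holds for $s$ and $L$. We prove it for $s'=s+\kappa/(4s+4)$ and $L+1$. Any exponent is then reached in finitely many steps. Note that Proposition \ref{p:decay} applies with the exponent $\bar s=\max\{s,2\}$.

\medskip\noindent\emph{Step 1: equal speeds.} By \eqref{e:m},
\begin{equation}\label{e:m1}
\int_j^{j+1}\|m_V\|_{L^2_x}^2\dd t\lesssim V^{2-4s/3}.
\end{equation}
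Hence $\int_j^{j+1}\mu_V^\cB\lesssim V^{-s}\min\{1,|\cB_j|^{1/2}V^{1+s/3}\}$. We bound the minimum by the power $\vartheta$ of its second entry, with $\vartheta$ slightly larger than $3/(\bar s+2)$, and we sum over $j$. Since $(s+3)/(\bar s+2)\le5/4$, this gives the first of the bounds
\begin{equation}\label{e:gain}
\int_1^\infty\mu_V^\cB\dd t\lesssim V^{-s+5/4+\eps},\qquad\int_1^\infty N_V\dd t\lesssim V^{-s-\lambda}.
\end{equation}
The second then follows from \eqref{e:N} and \eqref{e:Ps}.

\medskip\noindent\emph{Step 2: different speeds.} We claim that
\begin{equation}\label{e:I}
\int_1^\infty I_{V,V'}\dd t\lesssim V^{-s+\eps}\qquad\text{for all }V'\le V.
\end{equation}
Given a time interval, let $Q$ and $Q'$ be the integrals of $\|m_V\|^2_{L^2_x}$ and $\|m_{V'}\|_{L^2_x}^2$ over it. That interval contributes at most $V^{-3}(QQ')^{1/2}$ to \eqref{e:I}, so it suffices to have
\begin{equation}\label{e:QQ}
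QQ'\lesssim V^{6-2s+\eps}.
\end{equation}
If $s\le3$, this holds on $[1,\infty)$ by \eqref{e:trivial} and \eqref{e:gain}.

Let $s>3$. Since $m_{V'}\lesssim(V')^3$, the times $t\le(V/V')^3$ contribute $O(V^{-s})$ to \eqref{e:I}. On $[V^3,\infty)$, we have $Q\lesssim V^{3-s}$ by \eqref{e:gain}, and $Q'\lesssim V^{3-s+\eps}$ by \eqref{e:decay}. There remain $O(\log V)$ dyadic intervals $[T,2T]$, with $(V/V')^3\le T\le V^3$. Fix one of them, and put $W=\max\{V',T^{1/3}\}$. Then $V^{1/2}\le W\le V$, and we claim that
\[
Q\lesssim\min\big\{V^{3-s-\lambda},\,W^3V^{2-4s/3}\big\},\qquad Q'\lesssim V^\eps\min\big\{W^{3-s-\lambda},\,W^{5-4s/3}\big\}.
\]
The bounds on $Q$ follow from \eqref{e:gain} and \eqref{e:m1}, and so do those on $Q'$ when $W=V'$. When $W=T^{1/3}$, we use \eqref{e:decay} and \eqref{e:m}. They give $Q'\lesssim(V')^{2-\lambda}T^{-q}$ and $Q'\lesssim(V')^{2/3}T^{1-4q/3}$ for every $q<(s-1)/3$, which is the claim.

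If $s\ge6$, the second bounds on $Q$ and $Q'$ yield $QQ'\lesssim W^{8-4s/3}V^{2-4s/3+\eps}$. This implies \eqref{e:QQ}, because $W\ge V^{1/2}$.

If $3<s<6$, write $s=3+p$ and $W=V^\rho$. Combining the first bound on $Q'$ with either bound on $Q$, we obtain \eqref{e:QQ} unless both
\[
p-\lambda>\rho(p+\lambda)\qquad\text{and}\qquad\rho(3-p-\lambda)>\tfrac23(3-p).
\]
Multiplying these inequalities and simplifying gives $p(3+2\lambda-p)>15\lambda-3\lambda^2$. This is impossible, since the left side is at most $(31/18)^2<3$ and the right side equals $86/27>3$. So \eqref{e:I} holds.

\medskip\noindent\emph{Step 3: conclusion.} Apply Proposition \ref{p:entropy} with $s'$ and $L+1$. Raising $L$ decreases $N_V$ and $I_{V,V'}$. Also $f\one_{f>\theta_{L+1}}\lesssim(f-\theta_L)_+$, so $\hat\mu_V^\cB$ at level $L+1$ is bounded by a multiple of $\mu_V^\cB$ at level $L$. We have $s'+2\kappa<s+\lambda$ and $s'-\kappa/(2s')<s$. By \eqref{e:gain}, \eqref{e:I}, and Proposition \ref{p:decay}, the right-hand side of \eqref{e:entropy} is integrable on $[1,\infty)$. This gives \eqref{e:Ps} for $s'$.
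\end{proof}

\section{Uniform smoothness and convergence to equilibrium}\label{s:smooth}

We first convert the moment bounds into the two pointwise bounds that the method of \cite{HS} requires.

\begin{proposition}\label{p:pointwise}
There is $T_0$ such that $\underline\theta\le f\le\theta_{L_0}$ for $t\ge T_0$ and $|v|\le2$. For every $k$, we have $f\lesssim\vv^{-k}$ for $t\ge1$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{t:moments} with a large $s$, to be chosen. Since $\|m_V/V\|_{L^8_x}^8\lesssim V^{13-s}$, the function $\Lambda_0$ is bounded in $L^\infty_tL^8_x$. The first claim follows from Proposition \ref{p:bad} and the continuity of $f$. In particular, $\cB$ contains no point with $t\ge T_0$.

For $j\ge T_0+1$, we repeat the iteration in the proof of Proposition \ref{p:bad}, with $\phi=f$ only, and with
\[
\Theta_n=\theta+2(1-\tau_n\zeta_V)+(2-2^{-n})V^{-4}.
\]
Lemma \ref{l:energy} and \eqref{e:elliptic} yield \eqref{e:interp} with an additional factor $V^{C_0}$, where $C_0$ is an absolute constant. Thus $U_{n+1}\le C^{n+1}V^{C_0}U_n^{61/60}$. On the other hand,
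\[
U_0\le V^4\iint\Lambda_0\int_{\Sigma_V^*}g\lesssim V^{5-7s/8}.
\]
We choose $s\geq14$ with $7s/8>5+60C_0$. Then $U_n\to0$ for all large $V$, uniformly in $j$, so $f\le\theta+2V^{-4}$ on $\Sigma_V$. Hence $f\lesssim\vv^{-4}$ for $t\ge1$.

Finally, we use a barrier, as in \cite{CSS,HS,GH}. We have $\cT f=\mathcal Lf$, where
\[
\mathcal Lu=\nabla\cdot(A\nabla u)-(1-2f)B\cdot\nabla u+\tf u.
\]
Let $u=\vv^{-k}$ and $t\geq T_0$. The velocities with $\vs\ge\vv/4$ contribute $O(u\vv^{-4})$ to $\mathcal Lu$. For the others, we use Lemma \ref{l:radial} and the bound $\int_{B_1}f_*\dd v_*\gtrsim1$. We obtain
\[
\mathcal Lu\le\big(-c\vv^{-3}+C\vv^{-4}\log\vv\big)u\le0\qquad\text{for }|v|\ge R_k.
\]
Choose $C_k$ so that $f\le C_ku$ when $1\le t\le T_0$ or $|v|\le R_k$. On each bounded time interval, $f-C_ku$ is negative for large $|v|$. The maximum principle gives $f\le C_ku$ for all $t\ge1$.
\end{proof}

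We use two local estimates on the cylinders $Q_r=(-r^2,0]\times B_{r^3}\times B_r$. In both, $\mathsf A$ is uniformly elliptic and $u$ is smooth.
\begin{enumerate}
\item[(a)] If $\cT u=\nabla\cdot(\mathsf A\nabla u)+\mathsf B\cdot\nabla u+S$ in $Q_1$, with $\mathsf A$ and $\mathsf B$ bounded, then a H\"older norm of $u$ in $Q_{1/2}$ is at most $C(\|u\|_{L^\infty}+\|S\|_{L^\infty})$ \cite{GIMV}.
\item[(b)] If $\cT u=\mathsf A:D_v^2u+\mathsf B\cdot\nabla u+S$ in $Q_1$, with $\mathsf A$ and $\mathsf B$ H\"older continuous, then in $Q_{1/2}$ the functions $u$, $\nabla u$, and $D_v^2u$ are H\"older continuous, and $u$ is H\"older continuous in $x$ with an exponent larger than $2/3$. These norms are controlled by $\|u\|_{L^\infty}$ and a H\"older norm of $S$; see \cite[Theorem 2.12(a)]{HS} and \cite{IM}.
\end{enumerate}

\begin{proposition}\label{p:smooth}
The bounds \eqref{e:uniform} hold.
\end{proposition}

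\begin{proof}
It suffices to consider large $t$. Write $u\in\cX$ if, for some $\alpha>0$ and every $k$, the Euclidean $C^\alpha$ norm of $u$ on the unit ball centered at $(t,x,v)$ is $O(\vv^{-k})$, uniformly for large $t$. The convolution of an element of $\cX$ with $a$ or $b$ is bounded and uniformly H\"older continuous. Multiplication by such a function preserves $\cX$.

By Proposition \ref{p:pointwise} and Lemma \ref{l:elliptic}, $\xi\cdot A\xi\approx\vv^{-3}(|v\times\xi|^2+|\xi|^2)$ for $t\geq T_0$. Given $(t_0,x_0,v_0)$, let $M$ act as $\langle v_0\rangle^{-1/2}$ on $v_0^\perp$ and as $\langle v_0\rangle^{-3/2}$ on $\R v_0$. Following \cite{CSS,HS}, we compose with the map
\[
(t,x,v)\mapsto(t_0+t,\ x_0+Mx+tv_0,\ v_0+Mv).
\]
This preserves $\cT$. In $Q_1$, the new diffusion matrix $M^{-1}AM^{-1}$ is uniformly elliptic, and the new drift is bounded because $|B|\lesssim\vv^{-2}$. Returning to the original variables costs a power of $\langle v_0\rangle$, which the decay of $f$ absorbs. Thus (a) gives $f\in\cX$.

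It follows that $A$ and $\bar B$ are uniformly H\"older continuous. After the same change of variables, and a further kinetic rescaling by a negative power of $\langle v_0\rangle$, we may apply (b) with uniform constants. Let $\mathcal L_0=\cT-A:D_v^2-\bar B\cdot\nabla$, and let $\delta_h$ be the increment in $x$ by a vector $h$ with $|h|\le1$. We conclude that if $u$ is smooth and $u,\mathcal L_0u\in\cX$, then for some $\alpha>0$ and all $k$,
\begin{equation}\label{e:schauder}
\nabla u,\ D_v^2u\in\cX,\qquad|\delta_hu|\lesssim|h|^{2/3+2\alpha}\vv^{-k},\qquad|\delta_h\nabla u|\lesssim|h|^{1/3+\alpha}\vv^{-k}.
\end{equation}
The last bound follows from the others by interpolation in $v$. All of these bounds are uniform over families that satisfy the hypotheses uniformly.

Assume inductively that the derivatives of $f$ in $(x,v)$ of order at most $n$ lie in $\cX$, and that $D_v^2$ maps those of order at most $n-1$ into $\cX$. This holds for $n=0$. Let $u$ be a derivative of order at most $n$. Differentiating \eqref{e:nondiv}, we write $\mathcal L_0u$ as a sum of products. Each factor is one of the functions in the inductive hypothesis, or a convolution of $a$ or $b$ with a product of them, and each product has a factor of the first kind. Hence $\mathcal L_0u\in\cX$, and \eqref{e:schauder} holds for every such $u$.

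In particular, all of the factors just described are H\"older continuous in $x$ with an exponent larger than $1/3$. So $u_h=|h|^{-1/3}\delta_hu$ and $\mathcal L_0u_h$ lie in $\cX$, uniformly in $h$. Applying \eqref{e:schauder} to $u_h$ gives $|\delta_h^2u|\lesssim|h|^{1+\alpha}\vv^{-k}$, with a new $\alpha>0$. Therefore $u$ is $C^{1+\alpha}$ in $x$, and $\nabla_xu\in\cX$ by interpolation. This completes the induction. Time derivatives are then bounded by means of the equation.
\end{proof}

It remains to establish the convergence.

\begin{proof}[Proof of Theorem \textup{\ref{t:main}}]
By \eqref{e:uniform}, every limit in Lemma \ref{l:limit} has the mass, momentum, and energy of $f$. Two Fermi--Dirac distributions with the same moments satisfy $\int(F_1-F_2)(\psi(F_1)-\psi(F_2))\dd v=0$, so they coincide. Thus $F$ exists and is unique, and $f(t)\to F$ in the Schwartz topology. By the conservation laws and \eqref{e:H}, the relative entropy
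\[
H(t)=\mathcal H(f)-\mathcal H(F)=\iint\int_F^f\big(\psi(y)-\psi(F)\big)\dd y\dd v\dd x
\]
satisfies $H'=-D$. Since $H\gtrsim\|f-F\|_{L^2}^2$, the bound \eqref{e:rate} follows by interpolation with \eqref{e:uniform}, once we show that $H$ decays faster than any power of $t$.

Fix a large $N$. Let $t$ be large and $\tau\ge1$, and put
\[
\delta^2=H(t)-H(t+2\tau),\qquad\gamma=\tau^{-N}+\tau^3\delta.
\]
We claim that
\begin{equation}\label{e:Hgamma}
H(t+2\tau)\lesssim\gamma^{2-2\eps}.
\end{equation}
We may assume $\gamma\le1$. Call a quantity \emph{small} if it is $O(\gamma^{1-\eps})$ for every $\eps$. By interpolation, a function that is bounded in the Schwartz class is small in every Schwartz seminorm as soon as its Fourier transform is uniformly small. Choose $t'\in[t+\tau,t+2\tau]$ with $D(t')\le\delta^2$.

First, we show that $f(t')$ is nearly independent of $x$. Let $k\ne0$. If $|k|+|\eta|\ge\tau/2$, then $|\hat f(t',k,\eta)|\lesssim\tau^{-N}$ by \eqref{e:uniform}. Otherwise $|\eta+(t'-t)k|\ge\tau/2$. Since $\|J\|_{L^1_{x,v}}\lesssim D^{1/2}$, Duhamel's formula for \eqref{e:div} gives
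\[
|\hat f(t',k,\eta)|\le|\hat f(t,k,\eta+(t'-t)k)|+C\tau^2\int_t^{t'}D^{1/2}\lesssim\gamma.
\]
So $f(t')-h$ is small, where $h(v)=f(t',0,v)$. In particular, the moments of $h$ and $F$ differ by a small amount.

Next, the function $z\times(\tf_*\nabla f-\tf\nabla f_*)$ has $L^1$ norm $O(\delta)$ at time $t'$. Hence \eqref{e:cross} holds for $h$ up to a small error. The linear algebra that follows \eqref{e:cross}, with $p_0,p_1,p_2=0,e_1,e_2$, produces $\xi$ and $\beta$ such that $\nabla h-\tilde h(\xi-2\beta v)$ is uniformly small. We may take $\xi=\nabla\psi(h)(0)$ and $2\beta=\xi_1-\partial_1\psi(h)(e_1)$. Let $F_1$ be the Fermi--Dirac distribution with $\nabla\psi(F_1)=\xi-2\beta v$ and $F_1(0)=h(0)$. Its parameters tend to those of $F$ as $t\to\infty$. Up to a small error,
\[
\nabla(h-F_1)=(1-h-F_1)(\xi-2\beta v)(h-F_1).
\]
Along each ray from the origin, the coefficient of this linear equation is negative outside a fixed ball. Hence $(h-F_1)/\vv$ is uniformly small, and the moments of $F_1$ and $F$ differ by a small amount. The map from the coefficients of $\psi(F)$ to the moments of $F$ is a local diffeomorphism, because its Jacobian is a Gram matrix. It follows that $F_1-F$ is small, and so is $f(t')-F$.

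Now let $u=\psi(f)-\psi(F)$ at time $t'$. We may replace $\psi(f)$ by $u$ in the formula for $D$. Restricting to $v_*\in B_1$ and using Lemma \ref{l:elliptic}, we get
\[
\iint\vv^{-3}\tf|\nabla u|^2\lesssim D(t')+\sup_{\T^3\times B_1}|\nabla u|^2\lesssim\gamma^{2-\eps}.
\]
Since $1-f\gtrsim1$ and $|\nabla f|^2\lesssim f\|f\|_{C^2(v+B_1)}$, the function $\tf|\nabla u|^2$ decays rapidly in $v$. We can therefore remove the weight $\vv^{-3}$ by interpolation. The function $M=F/(1-F)$ is a Gaussian, and $Me^u=f/(1-f)\lesssim\tf$. The substitution $y\mapsto y/(1-y)$ in the definition of $H$, followed by the Gaussian logarithmic Sobolev inequality \cite{Gross}, gives
\[
H(t')\le\iint M(ue^u-e^u+1)\lesssim\iint\tf|\nabla u|^2+\int\Big(\int M(e^u-1)\dd v\Big)^2\dd x\lesssim\gamma^{2-2\eps}.
\]
As $H$ is nonincreasing, this proves \eqref{e:Hgamma}.

Finally, suppose that $H(2T)\ge T^{-n}$ for some large $T$. Take $\tau=T^{1/8}$, and take $N$ large and $\eps$ small in terms of $n$. Whenever $T\le t\le2T-2\tau$, the bound \eqref{e:Hgamma} gives
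\[
H(t)-H(t+2\tau)\gtrsim\tau^{-6}H(t+2\tau)^{1/(1-\eps)}\ge T^{-13/16}H(t+2\tau).
\]
Iterating over about $T^{7/8}/2$ steps, we obtain $H(2T)\le H(T)\exp(-cT^{1/16})$. For large $T$, this is a contradiction.
\end{proof}

\appendix

\section{Bounds on the coefficients}\label{s:A}

The following bounds are elementary. Versions of them appear in \cite{CSS,HS,GH}.

\begin{lemma}\label{l:potential}
Let $0\le h\le1$ on $\R^3$. Then $|A[h]|+|B[h]|^2\lesssim\Phi[h]\lesssim\|h\|_{L^1}^{2/3}$. For $Z\geq1$, we have $\Phi[h]\lesssim Z^2+\int h\vv^{-1}\dd v$ on $B_Z$. If $h\lesssim\vv^{-4}$, then $\Phi[h]\lesssim\vv^{-1}$ and $|B[h]|\lesssim\vv^{-2}$.
\end{lemma}

\begin{proof}
Splitting the integrals at $|z|=r$ gives $|B[h]|\lesssim r+\Phi[h]/r$ and $\Phi[h]\lesssim r^2+\|h\|_{L^1}/r$, and we optimize in $r$. For the second claim, split at $|v_*|=2Z$. For the third, split at $|z|=\vv/2$.
\end{proof}

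\begin{lemma}\label{l:elliptic}
Let $h\ge0$. If $h\ge c>0$ on a set $E\subset B_1$ with $|E|\ge|B_1|/2$, then
\[
\xi\cdot A[h]\xi\gtrsim\vv^{-3}\big(|v\times\xi|^2+|\xi|^2\big),
\]
with a constant depending only on $c$. If $h\lesssim\vv^{-6}$, the reverse inequality holds.
\end{lemma}

\begin{proof}
We have $8\pi\,\xi\cdot A[h]\xi=\int|z|^{-3}|v\times\xi-v_*\times\xi|^2h_*\dd v_*$. The $L^2(E)$ norm of an affine function is comparable to the norm of its coefficients, uniformly in $E$. This gives the lower bound. For the upper bound, split the integral at $|z|=\vv/2$.
\end{proof}

\begin{lemma}\label{l:radial}
Let $\phi$ be $\theta_L$ or a power of $\vv$. If $\vs\le\vv/4$, then
\[
|\nabla_v\cdot(a(z)\nabla\phi(v))|\lesssim\phi(v)\vv^{-4}\vs,\qquad-b(z)\cdot v\approx\vv^{-1}.
\]
\end{lemma}

\begin{proof}
In this region, $|z|\approx\vv$ and $z\cdot v\approx\vv^2$, which gives the second bound. Write $\nabla\phi=\phi_1v$ and $\nabla\phi_1=\phi_2v$, where $|\phi_1|\lesssim\phi\vv^{-2}$ and $|\phi_2|\lesssim\phi\vv^{-4}$. Since $a(z)v=a(z)v_*$, we have $\nabla_v\cdot(a\nabla\phi)=\phi_1\,b\cdot v_*+\phi_2\,v_*\cdot av_*$, and the first bound follows.
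\end{proof}

\end{document}
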